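\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\MM}{\mathbb M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
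\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sL}{\mathsf L}
\newcommand{\sN}{\mathsf N}
\newcommand{\sT}{\mathsf T}
\newcommand{\uu}{\mathfrak u}
\newcommand{\pp}{\mathfrak p}
\newcommand{\zz}{\mathfrak z}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bF}{\mathbf F}
\newcommand{\be}{\mathbf e}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}
\allowdisplaybreaks

\begin{document}

\title{The Singularity at a Moving Contact Line to All Orders:\\
Navier--Stokes Flow with Slip and Arbitrary Contact Angle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The singularity at a moving contact line is determined to all orders for the free boundary Navier--Stokes equations with surface tension, Navier slip and prescribed contact angle $\theta$, in two and three dimensions and for every $\theta\in(0,\pi)$. Every smooth drop with a smooth initial velocity evolves, for a short time, into a flow whose velocity, pressure and free surface have complete expansions in the functions $r^{j+k(\pi/\theta-1)}\log^l r$ of the distance $r$ to the contact line. The coefficients are smooth in time and along the line, and the leading terms are computed. Beyond $90^\circ$ the curvature can blow up algebraically and fluid particles can reach the contact line in finite time. Beyond $120^\circ$ the pressure can blow up algebraically as well.
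\end{abstract}

\section{Introduction}\label{sec:int}

Let $d\in\{2,3\}$, $\theta\in(0,\pi)$ and $\gamma\in[0,\infty)$. A viscous drop moving on the wall $\{x_d=0\}$ is described by the free boundary problem
\begin{equation}\label{fbp}
\left\{\begin{aligned}
\pa_tu+u\cdot\nabla u-\Delta u+\nabla p&=f, & \div u&=0 &&\text{in }\Omega(t),\\
(2Du-p)n&=-Hn, & V&=u\cdot n &&\text{on }\Gamma(t),\\
\gamma u+(2Du\,n)_{\tan}&=0, & u\cdot n&=0 &&\text{on }S(t),\\
&& \angle(\Gamma(t),S(t))&=\theta &&\text{on }\Lambda(t).
\end{aligned}\right.
\end{equation}
The drop $\Omega(t)\subset\{x_d>0\}$ is a bounded domain. Its boundary consists of the free surface $\Gamma(t)$ and the wetted part $S(t)$ of the wall, which meet in the contact line $\Lambda(t)$. We write $n$ for the outer unit normal, $V$ for the normal velocity, $H=\div_{\Gamma(t)}n$ for the curvature and $Du$ for the symmetric gradient. Density, viscosity and surface tension are scaled to one, $\gamma$ is the inverse slip length, and $f\in C^\infty(\R\times\R^d)$ is a given force.

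Slip removes the infinite dissipation found by Huh and Scriven \cite{HS}, but it does not make the flow smooth at a moving contact line \cite{FKB}. Local asymptotics predict a logarithmic pressure \cite{HM}, and Sprittles and Shikhmurzaev \cite{SS} observed that at obtuse angles an eigensolution with unbounded gradient dominates. For stationary flows we refer to Kr\"oner \cite{Kro}, who studied expansions at the contact point, and to Solonnikov \cite{Sol}. The evolution problem has been treated for $\theta=\pi/2$ \cite{Sch,Wat} and for a dynamic contact angle \cite{ZT,GT,GTY}; the norms in the latter works tolerate a singularity without identifying it. Bravin, Gnann, Kn\"upfer, Masmoudi, Roodenburg and Sauer \cite{Heat,Stokes} developed a higher regularity theory for Robin and Navier conditions on a fixed wedge, with a view to resolving such singularities. The closest result to ours is due to Gnann, Kn\"upfer, Lam, Masmoudi and Sauer \cite{GKLMS}. They treat two-dimensional Stokes flow near a resting wedge, for small angles and small data subject to two compatibility conditions, and they obtain the first terms of the expansion at the contact point. The present paper gives the whole expansion, with inertia, in both dimensions, for all angles and without smallness of the data.

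\medskip

The main obstacle is that the time derivative, the capillary force and the Robin condition all scale differently, so that the Mellin transform does not diagonalize the evolution. We therefore separate the evolution from the corner analysis. First we solve \eqref{fbp} in spaces just above the energy space, where no corner exponent is visible, and commute with $t\pa_t$ and with all vector fields tangent to the boundary. After this step, derivatives in time and along the contact line cost nothing and can be treated as terms of lower order. Second, the contact line is a stagnation line of the transverse flow in the co-moving frame. At leading order the free boundary problem therefore decouples into a Stokes problem with perfect slip on \emph{both} sides of an exact wedge, followed by an ordinary differential equation for the surface. The exponents of this problem are explicit. An iteration in the spirit of Kondrat'ev \cite{Kon} and of \cite{Heat} then gives all orders. Resonances only produce logarithms, so that no arithmetic condition on $\theta$ is needed.

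Several tools are borrowed. The passage from conormal regularity to expansions follows the scheme of \cite{Maz}. Regularity is gained from flows of vector fields as in the parameter trick of \cite{Ang}. The domain is flattened by a regularizing extension as in \cite{Lan}, combined with a Piola transform as in \cite{GKLMS}. Tangential derivatives and norms on transverse slices are used for three-dimensional contact lines in \cite{GTY}.

\medskip

To state the results, let $\Lambda(t)$ be a smooth family of closed curves (of points if $d=2$), locally parametrized by $x_\Lambda(t,y)$, $y\in\R^{d-2}$. Let $\nu(t,y)$ be its horizontal unit normal pointing out of $S(t)$, and $e_y$ its unit tangent. Objects involving $y$ are absent if $d=2$. We use polar coordinates in the normal planes,
\[
x=x_\Lambda+re_r,\qquad e_r=-\cos\ph^*\,\nu+\sin\ph^*\,e_d,\qquad e_\ph=\sin\ph^*\,\nu+\cos\ph^*\,e_d .
\]
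If $\Gamma(t)$ is given near $\Lambda(t)$ by $\ph^*=\theta+\vartheta(t,y,r)$, we normalize the angle by $\ph:=\theta\ph^*/(\theta+\vartheta)\in[0,\theta]$. We write $g\in\cO^q$ if $g(t,y,r,\ph)$ is smooth for small $r>0$ and
\[
\pa_t^i\pa_y^j(r\pa_r)^k\pa_\ph^lg=O(r^q)\quad\text{as }r\to0\qquad\text{for all }i,j,k,l,
\]
locally uniformly in $(t,y)$ and uniformly in $\ph$.

\begin{definition}[Conormal solution]\label{def-con}
A solution of \eqref{fbp} on an open time interval is called conormal if $\Lambda(t)$ is a smooth family, if $\Gamma(t)$, $u$ and $p$ are smooth up to the boundary away from $\Lambda(t)$, and if $u-u_\Lambda$, $rp$ and $\vartheta$ belong to $\cO^\delta$ for some $\delta>0$ and some smooth function $u_\Lambda(t,y)$.
\end{definition}

The first theorem supplies the solutions to be studied. A drop is called smooth if its free surface is a compact smooth manifold with boundary $\Lambda$.

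\begin{theorem}[Conormal Solutions]\label{thm-ex}
Let $\Omega$ be a smooth drop with contact angle $\theta$, and let $u_0\in C^\infty(\overline\Omega)^d$ be divergence free and tangent to the wall. Then \eqref{fbp} has a conormal solution on some interval $(0,T)$ which attains these data. More precisely, $\Omega(t)=\Phi(t,\Omega)$ with diffeomorphisms $\Phi(t)\to\mathrm{id}$ in $C^1(\overline\Omega)$, and $u(t)\circ\Phi(t)\to u_0$ uniformly as $t\downarrow0$. The solution is unique in the class of Proposition~\ref{prp-fix}.
\end{theorem}

Our main result describes every conormal solution to all orders. The admissible exponents are
\[
\cQ:=\{j+k\lambda_1:\ j,k\in\N_0\}\setminus\{0\},\qquad \lambda_1:=\frac\pi\theta-1 .
\]

\begin{theorem}[Complete Expansion]\label{thm-exp}
For every conormal solution there are integers $l_q\ge0$ and smooth functions $u_{ql}(t,y,\ph)$, $p_{ql}(t,y,\ph)$, $\vartheta_{ql}(t,y)$ such that for all $M>0$
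\[
\big(u-u_\Lambda,\ rp,\ \vartheta\big)-\sum_{q\in\cQ,\,q\le M}\ \sum_{l=0}^{l_q}\big(u_{ql},p_{ql},\vartheta_{ql}\big)\,r^q\log^lr\ \in\ \cO^M .
\]
\end{theorem}

The leading terms are explicit. Let $U:=\pa_tx_\Lambda\cdot\nu$ be the speed of the contact line, positive if it advances, and let $\be:=\cos(\pi\ph/\theta)e_r-\sin(\pi\ph/\theta)e_\ph$.

\begin{theorem}[Leading Singularities]\label{thm-lead}
Every conormal solution satisfies the following as $r\to0$, locally uniformly in $(t,y)$.
\begin{enumerate}
\item If $\theta<\frac\pi2$, then $\nabla u$ is bounded, $p=\frac{\gamma U}\theta\log r+O(1)$ and $H=\frac{\gamma U}\theta\log r+O(1)$.
\item If $\theta=\frac\pi2$, then
\[
u=u_\Lambda-\frac{\gamma U}\pi\,r\log r\;\be+O(r),\qquad p=\frac{2\gamma U}\pi\log r+O(1),\qquad H=\frac{4\gamma U}\pi\log r+O(1).
\]
\item If $\theta>\frac\pi2$, so that $\lambda_1<1$, there are a smooth function $A(t,y)$ and $\eps>0$ with
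\[
u=u_\Lambda+Ar^{\lambda_1}\be+O(r^{\lambda_1+\eps}),\qquad H=-2\lambda_1Ar^{\lambda_1-1}+O(r^{\lambda_1-1+\eps}),
\]
\[
p=\begin{cases}
\theta^{-1}\gamma U\log r+O(1)&\text{if }\theta<\frac{2\pi}3,\\[1mm]
\theta^{-1}(\gamma U+2A^2)\log r+O(1)&\text{if }\theta=\frac{2\pi}3,\\[1mm]
-\dfrac{4\lambda_1A^2}{\sin3\theta}\,r^{2\lambda_1-1}\cos\big((2\lambda_1-1)\ph\big)+O(r^{2\lambda_1-1+\eps})&\text{if }\theta>\frac{2\pi}3.
\end{cases}
\]
\end{enumerate}
\end{theorem}

Part (i) agrees with the law proved in \cite{GKLMS} for small angles, and $r^{\lambda_1}\be$ is the eigensolution of \cite{SS}. The threshold $2\pi/3$ is a nonlinear effect: the singular flow along the singularly curved surface generates vorticity of size $A^2r^{2\lambda_1-1}$. We are not aware of an earlier description of this effect. The theorem also shows when the slip model permits the rolling motion observed by Dussan and Davis \cite{DD}.

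\begin{corollary}[Particle Paths]\label{cor-roll}
Consider a conormal solution. If $\theta\le\pi/2$, no fluid particle reaches or leaves the contact line. If $\theta>\pi/2$ and $A(t_0,y_0)>0$, then a particle on $\Gamma(t_0)$ near $x_\Lambda(t_0,y_0)$, at distance $r$ from $\Lambda(t_0)$, reaches the contact line after the time
\[
\frac{r^{1-\lambda_1}}{(1-\lambda_1)A(t_0,y_0)}\,(1+o(1)).
\]
A particle on $S(t_0)$ at that distance left the contact line the same time before $t_0$. If $A(t_0,y_0)<0$, the same holds with $|A|$ in place of $A$ and with $\Gamma$ and $S$ exchanged.
\end{corollary}

\begin{remark}
If $u_0\cdot\nu\ne0$ at a point of the initial contact line, then $U\neq0$ nearby for small $t>0$. For $\gamma>0$ and $\theta<2\pi/3$ the pressure is then unbounded, although the data are smooth. Proposition~\ref{prp-sharp} shows for $d=2$ that a smooth force can create an arbitrary amplitude $A$ from a smooth drop at rest. We do not prove that $A\ne0$ for particular data with $f=0$, and we do not claim that the expansions converge.
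\end{remark}

Section~\ref{sec:pre} introduces the function spaces. The linearized evolution is solved in Section~\ref{sec:lin}, and conormal solutions are constructed in Section~\ref{sec:con}. Section~\ref{sec:exp} contains the analysis at the contact line and the proofs of the main theorems; it is independent of Sections~\ref{sec:pre}--\ref{sec:con} except for the proof of Theorem~\ref{thm-ex}. The model problem on the wedge is solved in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation and Function Spaces}

In Sections~\ref{sec:pre}--\ref{sec:con}, $\Omega$ is the initial drop, with faces $\Gamma$ and $S$ and edge $\Lambda$, and $\nu_\Gamma$ is the outer conormal of $\Gamma$. The letter $\eps$ denotes a positive number which may decrease from line to line. Constants are independent of $T\in(0,1]$.

Choose a smooth vector field $\xi$ near $\Gamma$ which is tangent to the wall and transversal to $\Gamma$. After multiplication by a solution of a transport equation we may assume that $\div\xi=0$, and that $\xi\cdot n=1$ on $\Gamma$. The flow of $-\xi$ defines collar coordinates $(x',b)\in\Gamma\times(-b_0,b_0)$. In these coordinates $\Omega$ is given by $b>0$, the wall by $x'\in\Lambda$, and the volume element by $dx'\,db$.

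We use the Sobolev spaces $H^\sigma(\Omega)$ and $H^\sigma(\Gamma)$. For $|\sigma|<\frac12$ the spaces $H^{\pm\sigma}$ are dual to each other and extension by zero is bounded. For $\sigma<0$, $\widetilde H^\sigma$ denotes the dual of $H^{-\sigma}(\Omega)$, that is, the space of elements of $H^\sigma(\R^d)$ supported in $\overline\Omega$. Let $Z_1,\dots,Z_N$ generate the module of smooth vector fields on $\overline\Omega$ which are tangent to both faces, and let $Z_0:=t\pa_t$. The space $H^{\sigma,m}$ consists of all $g$ with $Z^Ig\in H^\sigma$ for all products $Z^I$ of at most $m$ of the fields $Z_1,\dots,Z_N$.

Let $\Omega_e$ be the union of $\Omega$, its mirror image in the wall, and the interior of $S$. This is a Lipschitz domain, since its edge has the angle $2\theta\in(0,2\pi)$. For $0\le\sigma<\frac32$ let $\cV^\sigma$ be the space of restrictions to $\Omega$ of mirror symmetric, divergence free fields in $H^\sigma(\Omega_e)$. For $\sigma>\frac12$ these are the divergence free fields in $H^\sigma(\Omega)$ which are tangent to $S$, and we write $\sT v:=v\cdot n|_\Gamma$.

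For a Hilbert space $X$ and $\beta\ge0$, $H_T^\beta(X)$ is the space of all $g\in H^\beta((-\infty,T);X)$ which vanish for $t<0$, with the Slobodeckij norm. The embedding of $H^{\beta'}$ into $L^q$ for some $q>2$, H\"older's inequality and interpolation give
\begin{equation}\label{gain}
\|g\|_{H_T^\beta(X)}\lesssim T^\eps\|g\|_{H_T^{\beta'}(X)}\qquad\text{for }0\le\beta<\beta'<1 .
\end{equation}
A number $s\in(0,\frac14)$ will be fixed in Lemma~\ref{lem-var}. We set
\[
s':=\tfrac34s,\qquad\alpha:=\tfrac12-\tfrac s{32},\qquad\alpha_0:=\alpha-\tfrac{1-s}2=\tfrac{15}{32}s,\qquad\alpha_1:=\tfrac12+\tfrac s{32}.
\]

\begin{definition}[Parabolic spaces]
The spaces for solutions, data and coefficients are
\begin{align*}
\EE&:=\big\{(v,h):\ v\in H_T^\alpha(\cV^{1+s})\cap H_T^{1+\alpha_0}(L^2(\Omega)),\ h\in H_T^\alpha(H^{\frac32+s}(\Gamma)),\ \pa_th=\sT v\big\},\\
\GG&:=\big\{G:\ G,\nabla G,\pa_tG\in H_T^\alpha(H^{s-\frac12}(\Gamma))\big\}=H_T^\alpha(H^{\frac12+s}(\Gamma))\cap H_T^{1+\alpha}(H^{s-\frac12}(\Gamma)),\\
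\FF&:=H_T^{\alpha_0}(L^2(\Omega))\times H_T^\alpha(\widetilde H^{s-1})\times\GG,\\
\MM&:=H_T^{\alpha_1}(H^{1+s'}(\Omega)),\qquad\MM^\Gamma:=H_T^{\alpha_1}(H^{\frac12+s'}(\Gamma)).
\end{align*}
A subscript $m$, as in $\EE_m$, means that the Sobolev norms involved are also finite after applying up to $m$ of the fields $Z_0,\dots,Z_N$.
\end{definition}

The flow $g_\tau$ of $Z_j$, $j\ge1$, acts on $z=(v,h)\in\EE$ by
\begin{equation}\label{pull}
z_\tau:=\big(\det(\nabla g_\tau)(\nabla g_\tau)^{-1}v\circ g_\tau,\ j_\tau\,h\circ g_\tau\big),
\end{equation}
where $j_\tau$ is the Jacobian of $g_\tau|_\Gamma$. For $Z_0$ we use $z_\tau(t):=(e^{-\tau}v,h)(e^{-\tau}t)$ with $\tau\ge0$. These maps preserve $\EE$, including its constraints. Their generators $\bZ_j$ differ from $\pm Z_j$ by operators of order zero. Hence $\max_{|I|\le m}\|\bZ^Iz\|_\EE$ is a norm for $\EE_m$.

\subsection{Estimates in Conormal Spaces}

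\begin{lemma}[Extension]\label{lem-ext}
There is a linear operator $E$ with $Eh=h$ on $\Gamma$ and $Eh=0$ outside $\{b\le b_0/2\}$ which is bounded from $H^{\sigma-\frac12}(\Gamma)$ to $H^\sigma(\Omega)$ for all $\sigma\ge1$. Its iterated commutators with the fields $Z_j$ are bounded between the same spaces.
\end{lemma}

\begin{proof}
We use a partition of unity, half-space charts $\{x'_{d-1}\ge0\}$ on $\Gamma$, and in each chart an operator
\begin{equation}\label{moll}
h\mapsto\int K(x',b,\zeta)\,h(x'+b\zeta)\,d\zeta .
\end{equation}
Here $K$ is smooth with compact support and vanishes unless $\zeta_{d-1}\ge1$, and $K$ is normalized to give the trace $h$. A first derivative of \eqref{moll} is an operator of the same type plus $b^{-1}$ times one whose kernel has mean zero in $\zeta$. It is thus bounded from $H^{1/2}$ to $L^2$. Further derivatives may be put on $h$, and interpolation gives all $\sigma\ge1$. The commutator with $Z=Z'\cdot\nabla_{x'}+b\,Z''\pa_b$ consists of a term with the kernel $ZK$ and a term containing
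\[
\big(Z'(x',b)+bZ''(x',b)\zeta-Z'(x'+b\zeta,0)\big)\cdot(\nabla h)(x'+b\zeta).
\]
The bracket is $b$ times a smooth function. After an integration by parts in $\zeta$ the commutator is again of type \eqref{moll}.
\end{proof}

\begin{lemma}[Solenoidal fields]\label{lem-sol}
The spaces $\cV^\sigma$ form a complex interpolation scale in which smooth fields are dense. The operator $\sT$ maps $\cV^1$ onto the functions of mean zero in $H^{1/2}(\Gamma)$. The divergence has a right inverse $\mathsf B:H^{-s}(\Omega)\to H^{1-s}(\Omega)^d$ whose values are tangent to $S$.
\end{lemma}

\begin{proof}
By \cite{Ryc} there is one extension operator $\mathrm{Ext}$ from $\Omega_e$ to $\R^d$ which is bounded on all $H^\sigma$, $\sigma\in\R$. We cut it off and symmetrize it. Then $v\mapsto v-\nabla\Delta^{-1}\mathrm{Ext}\div v$ is a projection from the symmetric fields in $H^\sigma(\Omega_e)$ onto the divergence free ones, simultaneously for all $\sigma\ge0$. This gives the first assertion. If $k\in H^{1/2}(\Gamma)$ has mean zero, then $(Ek)\xi$ has the normal trace $k$ on $\Gamma$ and $0$ on $S$. Its divergence has mean zero and is removed by a Bogovski\u{\i} field in $H_0^1(\Omega)$. Finally, let $\mathsf Bg$ be the gradient of the Newton potential of $g$, extended evenly to $\Omega_e$ and by zero to $\R^d$.
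\end{proof}

The next lemma says that tangential derivatives reduce the effective dimension by $d-2$.

\begin{lemma}[Products]\label{lem-prod}
Let $k=2$ for functions on $\Omega$ and $k=1$ for functions on $\Gamma$. Suppose that $\sigma,\sigma_1,\sigma_2\in(-\frac12,\frac54)$ satisfy $\sigma\le\min\{\sigma_1,\sigma_2\}$, $\sigma_1+\sigma_2\ge0$ and $\sigma<\sigma_1+\sigma_2-\frac k2$. Then
\[
\|g_1g_2\|_{H^\sigma}\lesssim\|g_1\|_{H^{\sigma_1}}\|g_2\|_{H^{\sigma_2,4}} .
\]
On $\Omega$ the same holds for $\sigma_1=\sigma_2=s'$ with the target $\widetilde H^{s-1}$. Each of these products extends to a bounded map $H_T^{\alpha_1}\times H_T^\beta\to H_T^\beta$ for $0\le\beta\le\alpha_1$, whichever factor carries the four derivatives.
\end{lemma}

\begin{proof}
On $\R^k$, multiplication maps $H^{\sigma_1}\times H^{\sigma_2}$ to $H^\sigma$ under the three stated inequalities \cite[Theorem~8.3.1]{Hor}. This settles $d=2$. For $d=3$ we localize to coordinates in $\R\times\R^k$ whose first coordinate field is tangent to the boundary. We extend in the last $k$ variables by reflection, or by zero if the exponent is less than $\frac12$. Put $\sigma_3:=-\sigma$ and test the product with $g_3\in H^{\sigma_3}$. Let $(\kappa_j,\zeta_j)\in\R\times\R^k$ be the frequency of $g_j$, so that $\kappa_1+\kappa_2+\kappa_3=0$. By Peetre's inequality we may replace $\kappa_2$ by $0$ and $\kappa_3$ by $\kappa_1$ in the Sobolev weights, at the cost of a factor $\langle\kappa_2\rangle^{5/2}$. As $\langle\kappa_2\rangle^{5/2-4}$ is square integrable, it suffices to bound the convolution form on $L^2(\R^k)^3$ with the weight
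\[
\langle\kappa_1,\zeta_1\rangle^{-\sigma_1}\langle\zeta_2\rangle^{-\sigma_2}\langle\kappa_1,\zeta_3\rangle^{-\sigma_3}
\]
uniformly in $\kappa_1$. If $\sigma_1,\sigma_3\ge0$, the weight is largest for $\kappa_1=0$. If $\sigma_3<0$, then $\sigma_2>0$ and $\sigma_1+\sigma_3\ge0$, and the weight is bounded by a multiple of its value at $\kappa_1=0$ plus $\langle\zeta_1\rangle^{-\sigma_1-\sigma_3}\langle\zeta_2\rangle^{-\sigma_2}$. The rule on $\R^k$ applies to both terms. The case $\sigma_1<0$ is symmetric. The last assertion follows from the rule on $\R$, applied to the norms of the Fourier transforms in time, since $\alpha_1>\frac12$.
\end{proof}

\begin{lemma}[Composition]\label{lem-comp}
Let $m\ge8$, and let $c(x,Y)$ be smooth with $c(x,0)=0$. Then $\MM_m$ is an algebra which embeds into the continuous functions, and $Y\mapsto c(x,Y)$ is Lipschitz continuous on bounded subsets of $\MM_m$. The same holds for $\MM_m^\Gamma$.
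\end{lemma}

\begin{proof}
In the Leibniz and chain rules for at most $m$ derivatives, all differentiated factors but one carry at most $m/2\le m-4$ derivatives. Lemma~\ref{lem-prod} thus gives the algebra property. Sobolev's embedding, applied in the tangential and then in the transverse variables, gives $H^{1+s',4}(\Omega)\subset C(\overline\Omega)$. The space $H^{1+s'}\cap L^\infty$ is an algebra on which smooth functions act boundedly \cite[Chapter~5]{RS}. Hence $c$ and its derivatives define maps $H^{1+s',8}\to H^{1+s',4}$ which are Lipschitz on bounded sets. In view of the Slobodeckij norm, they map $H_T^{\alpha_1}(H^{1+s',8})$ boundedly to $H_T^{\alpha_1}(H^{1+s',4})$, up to their values at $Y=0$. The chain rule and Lemma~\ref{lem-prod} now bound $c(x,Y)$ in $\MM_m$. The mean value formula gives the Lipschitz estimate.
\end{proof}

\section{Resolvent Problem and Linear Evolution}\label{sec:lin}

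In this section we solve the following problem. Given $\bF=(F^0,F,G)\in\FF$, find $(v,h)\in\EE$ such that for almost all $t$ and all smooth $\psi\in\cV^1$
\begin{equation}\label{lin}
\int_\Omega\big((\pa_tv+v)\cdot\psi+2Dv:\nabla\psi\big)+\int_\Gamma\big((\nabla h+G)\cdot\nabla\sT\psi+h\,\sT\psi\big)=\int_\Omega F^0\cdot\psi+\langle F,\psi\rangle .
\end{equation}

\subsection{Variational Solution}

We complexify all spaces. Let $\sA$ be the operator in $\cV^0$ associated with the form $\int_\Omega(2Dv:\nabla\overline\psi+v\cdot\overline\psi)$ on $\cV^1$. By Korn's inequality it is self-adjoint and positive. Let $\sL:=1-\Delta_\Gamma$ with Neumann conditions, and let $K^\sigma$, $\sigma\in\R$, be the associated scale, with $K^\sigma=D(\sL^{\sigma/2})$ for $\sigma\ge0$. Then $K^\sigma=H^\sigma(\Gamma)$ for $-\frac12<\sigma<\frac32$, while for $\frac32<\sigma\le2$ the condition $\nu_\Gamma\cdot\nabla h=0$ is added. With $\Pi$ the mean value on $\Gamma$, set
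\[
\sN:=\sT\sA^{-1}\sT^*+\Pi .
\]

\begin{lemma}[Estimates above the energy space]\label{lem-var}
There is $s\in(0,\frac14)$ with the following properties.
\begin{enumerate}
\item $D(\sA^{\sigma/2})=\cV^\sigma$ for $0\le\sigma\le1+s$.
\item For $\Re\mu\ge0$ the operator $\mu+\sN\sL:K^{\frac32+s}\to K^{\frac12+s}$ is invertible, and
\[
\|h\|_{K^{3/2+s}}+|\mu|\|h\|_{K^{1/2+s}}\lesssim\|(\mu+\sN\sL)h\|_{K^{1/2+s}} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\sA:\cV^{1+\varrho}\to(\cV^{1-\varrho})^*$ is bounded for $|\varrho|<\frac12$ and invertible for $\varrho=0$. By \v Ne\u{\i}berg's theorem \cite{Sne,ABES}, an operator between two complex interpolation scales which is invertible at an interior point is invertible nearby, with consistent inverses. By Lemma~\ref{lem-sol} this applies for $|\varrho|\le s_0$, with some $s_0\in(0,\frac14)$. Assertion (i) holds for $\sigma\le1$ by interpolation. It follows for $\sigma=1+\varrho\le1+s_0$ because $D(\sA^{\sigma/2})=\sA^{-1}(\cV^{1-\varrho})^*$.

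Consequently $\sN:K^{\varrho-\frac12}\to K^{\varrho+\frac12}$ is bounded for $|\varrho|\le s_0$. Imaginary powers of $\sL$ are unitary. Hence
\[
\sN_\varrho:=\sL^{\frac14+\frac\varrho2}\,\sN\,\sL^{\frac14-\frac\varrho2},\qquad|\Re\varrho|<s_0,
\]
is a bounded holomorphic family of operators on $L^2(\Gamma)$. The surjectivity of $\sT$ in Lemma~\ref{lem-sol} gives
\[
\langle\sN g,g\rangle\gtrsim\|\sT^*g\|_{(\cV^1)^*}^2+|\Pi g|^2\gtrsim\|g\|_{K^{-1/2}}^2 .
\]
Thus $\sN_0$ is positive definite, and we can fix $s\in(0,s_0)$ such that $\Re\sN_s$ is positive definite. For $k:=\sL^{\frac14+\frac s2}h$ the equation $(\mu+\sN\sL)h=g$ becomes
\[
\mu k+\sN_s\sL^{\frac12}k=\sL^{\frac14+\frac s2}g .
\]
Testing with $\sL^{1/2}k$ and taking real parts bounds $\sL^{1/2}k$, and then the equation bounds $\mu k$. Invertibility holds at $\mu=0$ and extends to $\Re\mu\ge0$ by the method of continuity.
\end{proof}

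\subsection{Maximal Regularity}

\begin{proposition}[Resolvent problem]\label{prp-res}
There is $\mu_0\ge1$ such that for $\Re\mu\ge\mu_0$ the system
\[
(\mu+\sA)v+\sT^*\sL h=F^0+F,\qquad\mu h-\sT v=g
\]
has a unique solution in $\cV^{1+s}\times K^{\frac32+s}$. The solution operator is holomorphic in $\mu$, and
\[
\|v\|_{H^{1+s}}+|\mu|^{\frac{1+s}2}\|v\|_{L^2}+\|h\|_{K^{3/2+s}}+|\mu|\|h\|_{K^{1/2+s}}\lesssim|\mu|^{\frac{s-1}2}\|F^0\|_{L^2}+\|F\|_{\widetilde H^{s-1}}+\|g\|_{K^{1/2+s}} .
\]
\end{proposition}

\begin{proof}
By the spectral theorem and Lemma~\ref{lem-var}(i), the function $v_0:=(\mu+\sA)^{-1}(F^0+F)$ obeys the estimate claimed for $v$. Eliminating $v=v_0-(\mu+\sA)^{-1}\sT^*\sL h$, we obtain
\[
(\mu+\sN\sL)h=g+\sT v_0+\Pi h+\sT\,\mu(\mu+\sA)^{-1}\sA^{-1}\sT^*\sL h .
\]
The operator $\mu(\mu+\sA)^{-1}$ has norm $O(|\mu|^{s/2})$ from $\cV^1$ to $\cV^{1+s}$. The last two terms are therefore bounded in $K^{1/2+s}$ by a multiple of
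\[
|\mu|^{\frac s2}\|h\|_{K^{3/2}}\lesssim|\mu|^{-\frac s2}\big(\|h\|_{K^{3/2+s}}+|\mu|\|h\|_{K^{1/2+s}}\big).
\]
For large $|\mu|$, Lemma~\ref{lem-var}(ii) and a Neumann series give $h$. The estimate for $v$ follows, as $\sT^*\sL h\in\widetilde H^{s-1}$.
\end{proof}

\begin{proposition}[Conormal maximal regularity]\label{prp-lin}
Problem \eqref{lin} has a unique solution $(v,h)=\cS\bF\in\EE$, and $\nu_\Gamma\cdot(\nabla h+G)=0$ on $\Lambda$. The operator $\cS:\FF_m\to\EE_m$ is bounded for every $m\in\N_0$. For $|I|=m\ge1$,
\begin{equation}\label{tame-lin}
\|\bZ^I\cS\bF\|_\EE\le C_0\|Z^I\bF\|_\FF+C_m\|\bF\|_{\FF_{m-1}},
\end{equation}
where $C_0$ is independent of $m$.
\end{proposition}

\begin{proof}
Uniqueness follows by testing with $v$. For existence, let $k$ solve the Neumann problem
\[
\int_\Gamma\big((\nabla k+G)\cdot\nabla\chi+k\chi\big)=0\qquad\text{for all }\chi\in C^\infty(\Gamma).
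\]
The map $G\mapsto k$ is bounded from $H^{\frac12+s}$ to $H^{\frac32+s}$ by elliptic regularity. It is bounded from $H^{s-\frac12}$ to $H^{\frac12+s}$, because such a $G$ defines an element of $K^{s-\frac32}$. Hence $k\in H_T^\alpha(H^{\frac32+s})$ and $g:=-\pa_tk\in H_T^\alpha(H^{\frac12+s})$. We extend the data beyond $T$ with compact support. The Laplace transform of the problem for $(v,h-k)$ is the system of Proposition~\ref{prp-res}. We multiply its estimate by $|\mu|^\alpha$ and use Plancherel's identity on $\Re\mu=\mu_0$. By the Paley--Wiener theorem the solution vanishes for $t<0$. This proves the case $m=0$, and the boundary condition follows from $h-k\in K^{3/2+s}$.

Now let $\bF\in\FF_1$ and $z=\cS\bF$. We change variables in \eqref{lin} by the flow of $Z_j$ and transform $\psi$ like $v$ in \eqref{pull}. Then $z_\tau$ solves a problem of the same form, with coefficients and lower order terms which are smooth in $(\tau,x)$ and reduce to those of \eqref{lin} at $\tau=0$. The differences can be moved into the data. Indeed, smooth multiples of $\pa_tv$ are admissible in $F^0$, those of $\nabla h$ and $h$ in $G$, and all remaining terms in $F$. Thus $z_\tau=\cS(\bF_\tau+C_\tau z_\tau)$, where $\bF_\tau$ denotes the transformed data and $\|C_\tau\|_{\EE\to\FF}\lesssim|\tau|$. The difference quotients $(z_\tau-z)/\tau$ are therefore bounded in $\EE$, and in the limit
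\[
\bZ_j\cS\bF=\cS\big(\pm Z_j\bF+C\bF+C'\cS\bF\big).
\]
Here $C$ and $C'$ have smooth coefficients, so that $C:\FF_m\to\FF_m$ and $C':\EE_m\to\FF_m$ are bounded for all $m$. Induction on $m$ gives the assertion, with $C_0=\|\cS\|_{\FF\to\EE}$.
\end{proof}

\section{Conormal Solutions}\label{sec:con}

\subsection{Transformation to a Fixed Domain}

We extend $u_0$ to a smooth field $w$ near $\overline\Omega$ which is tangent to the wall. Adding a multiple of $\xi$ supported in $\{b\le0\}$, found by integration in $b$, we achieve $\div w=0$. Let $\Psi_t$ be the flow of $w$. For $(v,h)\in\EE$ we set $\eta:=Eh$ and
\begin{equation}\label{ansatz}
\Phi:=\Psi_t\circ\Theta,\qquad\Theta(x',b):=(x',b-\eta),\qquad u\circ\Phi:=w\circ\Phi+Bv,\qquad B:=\frac{\nabla\Phi}{\det\nabla\Phi},
\end{equation}
with $\Theta=\mathrm{id}$ outside the collar, and $\Omega(t):=\Phi(t,\Omega)$. The Piola transform $v\mapsto(Bv)\circ\Phi^{-1}$ preserves fluxes. Hence $u$ is divergence free and tangent to the wall. Since $\Psi_t$ preserves volume and the volume element is $dx'\,db$, the kinematic condition $V=u\cdot n$ is exactly $\pa_th=\sT v$.

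Let $N:=(\operatorname{cof}\nabla\Phi)n$ on $\Gamma$. By the divergence theorem the capillary energy is
\[
|\Gamma(t)|-\cos\theta\,|S(t)|=\int_\Gamma\cE(t,x,h,\nabla h),\qquad\cE:=|N|-\cos\theta\,N\cdot e_d .
\]
The first variation formula shows that $\cE_h-\div_\Gamma\cE_{\nabla h}=H\circ\Phi$, and that $\nu_\Gamma\cdot\cE_{\nabla h}=0$ on $\Lambda$ if and only if the contact angle is $\theta$. At $t=0$ and $h=0$ we have $N=(1+\xi\cdot\nabla h)n-\nabla h$. Therefore
\begin{equation}\label{hess}
\cE_{\nabla h\nabla h}(0,x,0,0)=\mathrm{Id},\qquad\nu_\Gamma\cdot\cE_{\nabla h}(0,x,0,0)=0\quad\text{on }\Lambda .
\end{equation}
With $\hat\psi:=(B\psi)\circ\Phi^{-1}$, the weak form of \eqref{fbp} states that for all smooth $\psi\in\cV^1$
\begin{equation}\label{weak}
\int_{\Omega(t)}\!\big((\pa_tu+u\cdot\nabla u-f)\cdot\hat\psi+2Du:\nabla\hat\psi\big)+\gamma\int_{S(t)}\!u\cdot\hat\psi+\int_\Gamma\big(\cE_{\nabla h}\cdot\nabla\sT\psi+\cE_h\,\sT\psi\big)=0 .
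\end{equation}

Put $Y:=(\eta,\nabla\eta,\pa_t\eta,v)$. The quantities $\nabla\Phi$, $\pa_t\Phi$, $B$ and $u\circ\Phi$ are smooth functions of $(t,x,Y)$ for small $t$ and $Y$. Pulling \eqref{weak} back to $\Omega$ gives \eqref{lin} with data $\cF(v,h)=(F^0,F,G)$ of the form
\begin{equation}\label{struct}
\begin{aligned}
F^0&=c_0+c_1\pa_tv+c_2\nabla Y,\\
\langle F,\psi\rangle&=\int_\Omega\big((c_3+c_4\nabla Y):\nabla\psi+c_5(\nabla Y,\nabla Y)\cdot\psi\big)+\int_{\Gamma\cup S}c_6\cdot\psi,\\
G&=c_7:=\cE_{\nabla h}(t,x,h,\nabla h)-\cE_{\nabla h}(0,x,0,0)-\nabla h
\end{aligned}
\end{equation}
for $t>0$, and $\cF=0$ for $t<0$. Here $c_0,\dots,c_6$ are smooth tensor valued functions of $(t,x,Y)$. The term $\cE_{\nabla h}(0,x,0,0)$ has been integrated by parts and included in $c_6$, using \eqref{hess}. The decisive property is
\begin{equation}\label{vanish}
c_1=0,\quad c_4=0,\quad c_7=0,\quad\pa_{\nabla h}c_7=0\qquad\text{at }t=0,\ Y=0 .
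\end{equation}
For $c_7$ this is \eqref{hess}. For $c_1$ and $c_4$ it holds because $\nabla\Phi=B=\mathrm{Id}$ there, and because $\nabla^2\eta$ enters $\nabla(u\circ\Phi)$ only with the factor $v$. This is the reason for moving the reference domain with $w$.

\subsection{Nonlinear Estimates}

\begin{lemma}\label{lem-nl}
For small $T$ and $z,\tilde z$ in the unit ball of $\EE_{10}$,
\[
\|\cF(z)\|_{\FF_{10}}\lesssim T^\eps,\qquad\|\cF(z)-\cF(\tilde z)\|_{\FF_{10}}\lesssim T^\eps\|z-\tilde z\|_{\EE_{10}} .
\]
If moreover $z\in\EE_m$ with $m>10$, then $\cF(z)\in\FF_m$, and for $|I|=m$
\begin{equation}\label{tame}
\|Z^I\cF(z)\|_\FF\le CT^\eps\|\bZ^Iz\|_\EE+C_m(\|z\|_{\EE_{m-1}}).
\end{equation}
Here $C$ and $\eps$ are independent of $m$, and $C_m$ is an increasing function.
\end{lemma}

\begin{proof}
Interpolation between the norms of $\EE$ gives $v\in H_T^{\alpha+s/8}(H^{1+s'})$ and $h\in H_T^{\alpha+s/4}(H^{\frac32+s'})$. Note that $\pa_t\eta=E\sT v$ and $\alpha+s/8>\alpha_1$. By \eqref{gain} and Lemma~\ref{lem-ext} we obtain for every $m\ge0$
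\begin{equation}\label{small}
\|Y\|_{\MM_m}+\|(h,\nabla h)\|_{\MM_m^\Gamma}\lesssim T^\eps\|z\|_{\EE_m} .
\end{equation}
In particular $Y$ is uniformly small on the unit ball of $\EE_{10}$, so that \eqref{struct} is defined. Furthermore, $\|z\|_{\EE_m}$ bounds the $Z$-derivatives up to order $m$ of
\begin{equation}\label{top}
\nabla Y\in H_T^\alpha(H^s),\qquad\pa_tv\in H_T^{\alpha_0}(L^2),\qquad\nabla^2h,\ \nabla\pa_th\in H_T^\alpha(H^{s-\frac12}(\Gamma)).
\end{equation}

We split each coefficient $c$ in \eqref{struct}, and each of its derivatives, into $c(0,x,0)1_{t>0}$ and a smooth function of $(x,t_+,Y)$ which vanishes at $(t_+,Y)=0$. The first part is smooth in $x$, and $\|1_{t>0}\|_{H_T^\alpha}\lesssim T^\eps$ because $\alpha<\frac12$. By \eqref{small} and Lemma~\ref{lem-comp}, the second part has norm and Lipschitz constant $O(T^\eps)$ in $\MM_{10}$ or $\MM_{10}^\Gamma$. This treats $c_0$, $c_3$ and $c_6$.

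By \eqref{vanish}, the terms $c_1\pa_tv$ and $c_4\nabla Y$ are products of such a small coefficient with a quantity in \eqref{top}, and Lemma~\ref{lem-prod} applies. The term $c_2\nabla Y$ is bounded in $H_T^\alpha(L^2)$, and hence is small in $H_T^{\alpha_0}(L^2)$ by \eqref{gain}. In $c_5(\nabla Y,\nabla Y)$ both factors $\nabla Y$ are $O(T^\eps)$ in $H_T^{\alpha_1}(H^{s'})$, and we use the product into $\widetilde H^{s-1}$. Finally, $G$ vanishes at $t=0$, and for $\pa\in\{\nabla,\pa_t\}$
\[
\pa G=(\pa c_7)+(\pa_hc_7)\,\pa h+(\pa_{\nabla h}c_7)\,\nabla\pa h .
\]
The first two terms are $O(T^\eps)$ by the splitting above, since $\pa h$ is $O(T^\eps)$ in $\MM_{10}^\Gamma$. The third is covered by \eqref{vanish}, \eqref{top} and Lemma~\ref{lem-prod} on $\Gamma$. This proves the first two estimates.

In Lemma~\ref{lem-prod} one factor needs no conormal derivatives. The same argument therefore shows that the linearization satisfies $\|\cF'(z)\|_{\EE\to\FF}\le CT^\eps$ on the unit ball of $\EE_{10}$. By the chain rule and the commutator bounds of Lemma~\ref{lem-ext}, $Z^I\cF(z)$ equals $\pm\cF'(z)\bZ^Iz$ plus products in which every factor carries at most $m-1$ derivatives. All factors but one carry at most $m/2\le m-5$ of them. These products are bounded in terms of $\|z\|_{\EE_{m-1}}$, which gives \eqref{tame}.
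\end{proof}

\begin{proposition}\label{prp-fix}
For small $T$ there is a unique $z=(v,h)\in\EE_{10}$ for which \eqref{ansatz} defines a solution of \eqref{weak}. It belongs to $\EE_m$ for every $m$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prp-lin} and Lemma~\ref{lem-nl} there is $T_0$ such that, for all $T\le T_0$, $\cS\cF$ is a contraction from the unit ball of $\EE_{10}$ into the ball of radius $\frac12$. We may assume $C_0CT_0^\eps\le\frac12$. By \eqref{tame-lin} and \eqref{tame}, the iterates $z_{j+1}=\cS\cF(z_j)$, $z_0=0$, satisfy
\[
\|\bZ^Iz_{j+1}\|_\EE\le\tfrac12\|\bZ^Iz_j\|_\EE+C_m'(\|z_j\|_{\EE_{m-1}})\qquad\text{for }|I|=m>10 .
\]
By induction on $m$ they are bounded in every $\EE_m$, and so their limit $z$ lies in every $\EE_m$. Let $\tilde z\in\EE_{10}$ be a solution which agrees with $z$ up to a time $t_1\in[0,T)$. The norm of $\tilde z-z$ on $(-\infty,t_1+\tau)$ tends to zero as $\tau\downarrow0$. For small $\tau$, $\tilde z$ thus lies in the unit ball for this interval and equals $z$ there. This proves uniqueness.
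\end{proof}

\subsection{Pointwise Estimates}

\begin{proposition}\label{prp-point}
The solution of Proposition~\ref{prp-fix} is a conormal solution of \eqref{fbp} on $(0,T)$, with $\delta=s$.
\end{proposition}

\begin{proof}
For $t>0$, the functions $v$ and $h$ depend smoothly on $t$ in $H^{1+s,m}(\Omega)$ and $H^{\frac32+s,m}(\Gamma)$ for all $m$. All bounds below are locally uniform in $t>0$.

\emph{Step 1: Pressure.} By Proposition~\ref{prp-lin} and \eqref{hess} we have $\nu_\Gamma\cdot\cE_{\nabla h}=0$ on $\Lambda$, so the contact angle is $\theta$. Let $R(\psi)$ denote the left-hand side of \eqref{weak} for smooth $\psi$ tangent to $S$. After an integration by parts on $\Gamma$, the estimates of Lemma~\ref{lem-nl} show that $R$ and all its derivatives $Z^IR$ lie in $\widetilde H^{s-1}$. As $R$ vanishes on $\cV^{1-s}$, the function $P:=\mathsf B^*R\in H^s(\Omega)$ satisfies $R(\psi)=\int_\Omega P\div\psi$. The divergence commutes with the action \eqref{pull} on $\psi$. Difference quotients therefore show that $P\in H^{s,m}$ for all $m$, smoothly in $t$. With $p:=P\circ\Phi^{-1}$, the Navier--Stokes equations hold in $\Omega(t)$. There all functions are smooth, since the $Z_j$ span all directions.

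\emph{Step 2: The map $\Phi$.} Near $\Lambda$ we use coordinates $x'=(y,a)$ on $\Gamma$ with $a\ge0$, and we write $(a,b)=\rho(\cos\chi,\sin\chi)$. In the rest of this proof the classes $\cO^q$ refer to $(t,y,\rho,\chi)$. Let $\cT^I$ denote products of the tangent fields $\pa_t$, $\pa_y$ and $\rho\pa_\rho=a\pa_a+b\pa_b$. By Sobolev's embedding, $\cT^I\nabla h$ and $\cT^Iv$ are H\"older continuous with exponent $s$ in the transverse variables. If $g$ is bounded and $\rho\pa_\rho g$ is continuous, then $\rho\pa_\rho g$ vanishes at $\rho=0$. Hence
\[
h=h_0(t,y)+a\,h_1(t,y)+\cO^{1+s},\qquad|\cT^I(v-v|_{\rho=0})|\lesssim\rho^s,
\]
with smooth $h_0$, $h_1$ and $v|_{\rho=0}$. In \eqref{moll}, $h$ is evaluated only at points whose distance to $\Lambda$ is comparable to $\rho$. Thus $\eta$, and hence $\Phi$, is the sum of a smooth function and an element of $\cO^{1+s}$. Away from $\Lambda$, $\Phi$ is smooth up to the boundary.

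\emph{Step 3: Angular derivatives.} For $g\in\{\nabla v,P\}$, Hardy's inequality in the variables $(a,b)$ gives $\rho^{-s}\cT^Ig\in L^2$. Sobolev's embedding in $(t,y,\log\rho)$ then gives $\|\cT^Ig\|_{L_\chi^2}\lesssim\rho^{s-1}$. So $W:=u\circ\Phi-(u\circ\Phi)|_{\rho=0}$ and $Q:=\rho P$ satisfy
\begin{equation}\label{ang}
\|\cT^IW\|_{H_\chi^{j+1}}+\|\cT^IQ\|_{H_\chi^j}\lesssim\rho^s\qquad\text{for all }I
\end{equation}
with $j=0$. By Step~2, the physical derivatives multiplied by $\rho$ are combinations of $\pa_\chi$, $\rho\pa_\rho$, $\rho\pa_y$ and $\rho\pa_t$ with coefficients in $\cO^0$. The coefficient of $\pa_\chi$ in $\rho\nabla$ is a vector $\mathbf m$ with $|\mathbf m|\gtrsim1$. The momentum equation and the differentiated divergence equation read
\[
|\mathbf m|^2\pa_\chi^2W-\mathbf m\,\pa_\chi Q=R_1,\qquad\mathbf m\cdot\pa_\chi^2W=R_2 .
\]
Up to terms in $\cO^1$, the right-hand sides are linear combinations of $\cT^IW$, $\cT^I\pa_\chi W$ and $\cT^IQ$, with coefficients in $\cO^0+\cO^1W$. The system can be solved for $\pa_\chi^2W$ and $\pa_\chi Q$. Thus \eqref{ang} for $j$ implies \eqref{ang} for $j+1$, and $W,Q\in\cO^s$. The same argument, with a normal coordinate in place of $\chi$, gives smoothness up to $\Gamma\setminus\Lambda$ and $S\setminus\Lambda$. The identity $R(\psi)=\int_\Omega P\div\psi$ now yields the stress conditions in \eqref{fbp}.

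\emph{Step 4: Change of coordinates.} The contact line $x_\Lambda(t,y):=\Phi(t,y,0,0)$ is smooth. Let $(y^*,r,\ph^*)$ be the coordinates of Section~\ref{sec:int}, evaluated at $\Phi(t,y,a,b)$. By Step~2,
\[
y^*=y+\cO^1,\qquad r(\cos\ph^*,\sin\ph^*)=M(t,y)(a,b)+\cO^{1+s}
\]
with a smooth invertible matrix $M$. For small $\rho$, the map $(t,y,\log\rho,\chi)\mapsto(t,y^*,\log r,\ph^*)$ therefore has bounded derivatives of all positive orders and a Jacobian bounded away from zero. The same is true of its inverse, and of its restriction to the face $\chi=0$. Since $r\sim\rho$, the classes $\cO^q$ are preserved. On the face $\chi=0$ we have $\ph^*=\theta+\cO^s$ by Step~1, that is, $\vartheta\in\cO^s$. Hence the passage from $\ph^*$ to $\ph$ preserves the classes as well. A smooth function of $(t,y)$ differs from the same function of $(t,y^*)$ by an element of $\cO^1$, and the assertion follows.
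\end{proof}

\section{Expansion at the Contact Line}\label{sec:exp}

In this section we fix a conormal solution. We may assume $\delta<\min\cQ=\min\{1,\lambda_1\}$.

\subsection{Reduction to the Wedge}

Letting $r\to0$ in the conditions $u\cdot n=0$ on $S(t)$ and $V=u\cdot n$ on $\Gamma(t)$, we see that $u_\Lambda-\pa_tx_\Lambda$ is orthogonal to both limiting normals. As $\sin\theta\ne0$, this means
\begin{equation}\label{stag}
u_\Lambda-\pa_tx_\Lambda\ \parallel\ e_y,\qquad\text{in particular }u_\Lambda\cdot\nu=U .
\end{equation}
We set $\uu:=u-u_\Lambda$, with components $\uu_r,\uu_\ph,\uu_y$, as well as $\pp:=rp$ and $\zz:=(\uu,\pp,\vartheta)$. Let $j\zz$ be the collection of derivatives of $\zz$ of order at most two with respect to $\pa_t$, $\pa_y$, $r\pa_r$ and $\pa_\ph$. The operator $\cL$ is defined in \eqref{pencil}.

\begin{lemma}\label{lem-red}
For small $r$, problem \eqref{fbp} takes the form
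\begin{equation}\label{red}
\cL(r\pa_r)\zz=\cN(t,y,\ph,r,j\zz),
\end{equation}
where $\cN$ is smooth near $(r,j\zz)=0$, and both $\cN$ and $\pa_{j\zz}\cN$ vanish at $(r,j\zz)=0$.
\end{lemma}

\begin{proof}
The vectors $\pa_t\nu$ and $\pa_y\nu$ are parallel to $e_y$. In the coordinates $(t,y,r,\ph^*)$ we therefore have
\begin{equation}\label{grad}
r\nabla=e_r\,r\pa_r+e_\ph\,\pa_{\ph^*}+rg\,e_y\pa_y,\qquad r\pa_t|_x=r\pa_t-(\pa_tx_\Lambda+r\pa_te_r)\cdot r\nabla,
\end{equation}
with a smooth function $g(t,y,r,\ph^*)$. In passing to $\ph$, the derivative $\pa_{\ph^*}$ becomes $\frac\theta{\theta+\vartheta}\pa_\ph$, and each $\pa\in\{\pa_t,\pa_y,r\pa_r\}$ becomes $\pa-\frac{\ph\,\pa\vartheta}{\theta+\vartheta}\pa_\ph$. On $\Gamma(t)$ the normal and the kinematic condition are
\begin{equation}\label{kin}
n\ \parallel\ e_\ph-(r\pa_r\vartheta)e_r-rg(\pa_y\vartheta)e_y,\qquad\big(u_\Lambda-\pa_tx_\Lambda+\uu-r(\pa_t\vartheta)e_\ph-r\pa_te_r\big)\cdot n=0,
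\end{equation}
and $rH=r\nabla\cdot n$. We multiply the momentum equation by $r^2$, and the divergence equation and the stress conditions by $r$. Then every equation states that a smooth function of $(t,y,\ph,r,j\zz)$ vanishes.

Each term containing $\pa_t$, $\pa_y$, the convection, the force or the friction carries an explicit factor $r$. By \eqref{stag} and \eqref{kin}, so does each term containing $u_\Lambda$. If we delete these terms, we are left with the stationary Stokes system for $(\uu_r,\uu_\ph,p)$ and the Laplace equation for $\uu_y$ in the normal plane. The boundary conditions are perfect slip on the wall, and tangency and the stress balance on the planar curve $\ph^*=\theta+\vartheta$. This problem is solved by $\zz=0$. The linearized curvature of the curve is $-\pa_r^2(r\vartheta)$, so that the linearization at $\zz=0$ is $\cL(r\pa_r)$.
\end{proof}

\subsection{Vorticity and Pressure}

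The pressure is most easily found through the vorticity in the normal plane,
\[
\omega:=e_\ph\cdot\pa_ru-r^{-1}e_r\cdot\pa_{\ph^*}u .
\]
In this subsection $\pa_r$ is taken at fixed $\ph^*$. Let $\tau$ and $n'$ be the unit tangent and normal of the cross-section of $\Gamma(t)$, oriented like $e_r$ and $e_\ph$. Its curvature $k$ is defined by $\pa_\tau n'=k\tau$.

\begin{lemma}\label{lem-vort}
We have $\uu\cdot n'\in\cO^{1+\delta}$ on $\Gamma(t)$, and the planar divergence of $\uu$ is a function of $(t,y)$ up to $\cO^\delta$. Moreover,
\begin{gather}
\pa_rp+r^{-1}\pa_{\ph^*}\omega\in\cO^{\delta-1},\qquad r^{-1}\pa_{\ph^*}p-\pa_r\omega\in\cO^{\delta-1},\label{cr}\\
\omega=\gamma U+\cO^\delta\quad\text{at }\ph=0,\qquad\omega=-2k\,\uu\cdot\tau+\cO^\delta\quad\text{at }\ph=\theta .\label{crbc}
\end{gather}
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{stag} and \eqref{kin}, since $n\cdot e_y\in\cO^{1+\delta}$ and $\pa_te_r\parallel e_y$. By \eqref{grad} the planar divergence equals $-g\,e_y\cdot\pa_yu$, which gives the second. In particular its gradient lies in $\cO^{\delta-1}$. The same is true of $\pa_tu+u\cdot\nabla u-f$, and of the difference between $\Delta u$ and the planar Laplacian of $u$. Hence \eqref{cr} follows from the planar identity $\Delta u=\nabla\div u+\nabla^\perp\omega$.

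On the wall we have $e_\ph\cdot\pa_ru=0$ and $e_r=-\nu$. The Navier condition gives $\omega=-\gamma u\cdot e_r=\gamma U+\cO^\delta$. On the free surface, $\omega=n'\cdot\pa_\tau u-\tau\cdot\pa_{n'}u$, and the tangential stress condition gives $n'\cdot\pa_\tau u+\tau\cdot\pa_{n'}u\in\cO^\delta$. Therefore
\[
\omega=2n'\cdot\pa_\tau\uu+\cO^\delta=2\pa_\tau(\uu\cdot n')-2k\,\uu\cdot\tau+\cO^\delta=-2k\,\uu\cdot\tau+\cO^\delta .\qedhere
\]
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm-ex}]
We combine Propositions~\ref{prp-fix} and \ref{prp-point}. The initial data are attained because $Y\in\MM_{10}$ is continuous and vanishes at $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-exp}]
Let $\cP^M$ be the set of sums of an element of $\cO^M$ and finitely many terms $a(t,y,\ph)r^q\log^lr$ with smooth $a$ and $q\in\cQ$. By assumption $\zz\in\cP^\delta$. Suppose that $\zz\in\cP^M$ for some $M\ge\delta$. Then also $j\zz\in\cP^M\subset\cO^\delta$. We expand $\cN$ in \eqref{red} in a Taylor polynomial with respect to $(r,j\zz)$, of so high a degree that the remainder lies in $\cO^{M+\delta}$. By Lemma~\ref{lem-red}, each monomial contains a factor $r$ or at least two factors from $j\zz$. The set $\cQ$ contains $1$ and is closed under addition. Hence $\cL(r\pa_r)\zz\in\cP^{M+\delta}$, and Lemma~\ref{lem-mel} gives $\zz\in\cP^{M+\delta/2}$.

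By induction $\zz\in\cP^M$ for all $M$. The coefficients do not depend on $M$, since the functions $r^q\log^lr$ are asymptotically independent. Terms with $q>M$ belong to $\cO^M$. Finally, the frame $(e_r,e_\ph,e_y)$ is a smooth function of $(t,y,\ph,\vartheta)$, so that the Cartesian components of $u$ have an expansion of the same kind.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lead}]
\emph{Step 1: Velocity.} By Theorem~\ref{thm-exp}, $\zz\in\cO^q$ for all $q<\min\cQ$. If $\lambda_1<1$, then $\cN\in\cO^{\lambda_1+\eps}$. The first term of the expansion thus comes from the simple pole of $\cL^{-1}$ at $\lambda_1$, and Lemma~\ref{lem-pen} gives
\begin{equation}\label{obtuse}
(\uu,\pp,\vartheta)=A(t,y)\,r^{\lambda_1}\Big(\be,\,0,\,\frac2{\lambda_1+1}\Big)+\cO^{\lambda_1+\eps}.
\end{equation}
If $\lambda_1\ge1$, then $\cN=r\,\pa_r\cN(t,y,\ph,0,0)+\cO^{1+\eps}$, whose Mellin transform has at most a simple pole at $\lambda=1$. Lemma~\ref{lem-pen} now gives
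\begin{equation}\label{acute}
\uu=A_0(t,y)\,r\log r\;\be+r\,a(t,y,\ph)+\cO^{1+\eps},\qquad\text{with }A_0=0\text{ if }\lambda_1>1 .
\end{equation}

\emph{Step 2: Pressure.} If $\lambda_1\ge1$, then $k\,\uu\cdot\tau\in\cO^\eps$. If $\lambda_1<1$, then \eqref{obtuse} gives $k=-2\lambda_1Ar^{\lambda_1-1}$ and $\uu\cdot\tau=-Ar^{\lambda_1}$ to leading order. With $\beta:=2\lambda_1-1$, the second condition in \eqref{crbc} becomes
\begin{equation}\label{vortbc}
\omega|_{\ph=\theta}\in\cO^\eps\quad\text{if }\beta>0,\qquad\omega|_{\ph=\theta}=-4\lambda_1A^2r^\beta+\cO^{\beta+\eps}\quad\text{if }\beta\le0 .
\end{equation}
The functions $p$ and $\omega$ have expansions with exponents in $\cQ-1\subset(-1,\infty)$. Consider the terms $p_*$ and $\omega_*$ of an exponent $q\in(-1,0]$, and suppose that all terms of smaller exponent vanish. By \eqref{cr} they solve the Cauchy--Riemann equations
\[
\pa_rp_*=-r^{-1}\pa_\ph\omega_*,\qquad r^{-1}\pa_\ph p_*=\pa_r\omega_*
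\]
in the exact wedge. A harmonic function $r^q\sum_lg_l(\ph)\log^lr$ which vanishes on both sides is zero. Indeed, its top coefficient solves $g''+q^2g=0$ with Dirichlet conditions, and $|q|<\pi/\theta$. So $\omega_*$ is determined by its boundary values, and $p_*$ is determined by $\omega_*$, up to a function of $(t,y)$ if $q=0$. By \eqref{crbc} and \eqref{vortbc}, all terms with $q<\min\{0,\beta\}$ vanish, and the terms with $q=\min\{0,\beta\}$ are
\begin{align*}
\beta>0:&&\omega_*&=\gamma U\Big(1-\frac\ph\theta\Big),&p_*&=\frac{\gamma U}\theta\log r+p_0(t,y),\\
\beta=0:&&\omega_*&=\gamma U\Big(1-\frac\ph\theta\Big)-2A^2\frac\ph\theta,&p_*&=\frac{\gamma U+2A^2}\theta\log r+p_0(t,y),\\
\beta<0:&&\omega_*&=-4\lambda_1A^2r^\beta\frac{\sin\beta\ph}{\sin\beta\theta},&p_*&=4\lambda_1A^2r^\beta\frac{\cos\beta\ph}{\sin\beta\theta}.
\end{align*}
Since $\beta\theta=2\pi-3\theta$, this proves all formulas for $p$.

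\emph{Step 3: The right angle.} Let $\theta=\pi/2$, and insert \eqref{acute} into the planar divergence and into $\omega$. By Lemma~\ref{lem-vort} and Step~2,
\[
A_0\cos2\ph+2a_r+\pa_\ph a_\ph\ \text{ is independent of }\ph,\qquad-A_0\sin2\ph+2a_\ph-\pa_\ph a_r=\gamma U\Big(1-\frac{2\ph}\pi\Big),
\]
and $a_\ph=0$ at $\ph\in\{0,\pi/2\}$. Eliminating $a_r$, we obtain
\[
\pa_\ph^2a_\ph+4a_\ph=4A_0\sin2\ph+2\gamma U\Big(1-\frac{2\ph}\pi\Big).
\]
Testing with $\sin2\ph$ gives $\pi A_0+\gamma U=0$.

\emph{Step 4: Curvature.} We use $H=p-2n\cdot Du\,n$. For $\theta<\pi/2$, $\nabla u$ is bounded by \eqref{acute}. In the other cases, $n\cdot Du\,n$ is given to leading order by $r^{-1}(\pa_\ph\uu_\ph+\uu_r)$ at $\ph=\theta$. This equals $A_0\log r+O(1)$ for $\theta=\pi/2$, and $\lambda_1Ar^{\lambda_1-1}+O(r^{\lambda_1-1+\eps})$ for $\theta>\pi/2$. The formulas for $H$ follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-roll}]
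By \eqref{grad} and \eqref{stag}, the distance of a particle to $\Lambda(t)$ satisfies $\dot r=e_r\cdot(u-\pa_tx_\Lambda)=\uu_r$ as long as $r>0$. If $\theta\le\pi/2$, then $|\dot r|\lesssim r|\log r|$. Hence $\log|\log r|$ stays bounded, and $r$ can neither reach nor leave zero. Let $\theta>\pi/2$. While $r>0$, particles on $\Gamma(t)$ or $S(t)$ stay there, and $\dot y$ is bounded. By \eqref{obtuse},
\[
\frac d{dt}\frac{r^{1-\lambda_1}}{1-\lambda_1}=\mp A(t,y)+O(r^\eps),
\]
with the upper sign on $\Gamma(t)$ and the lower sign on $S(t)$. Integration gives the assertion.
\end{proof}

We finally show that the equations impose no constraint on $A$.

\begin{proposition}[Sharpness]\label{prp-sharp}
Let $d=2$ and $\theta>\pi/2$, and let $A\in C^\infty(\R)$ vanish for $t\le0$. There are $T>0$, a smooth force $f$ and a conormal solution on $(-\infty,T)$ which is a smooth drop at rest for $t\le0$, and which has the amplitude $A(t)$ at one of its contact points.
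\end{proposition}

\begin{proof}
Consider \eqref{red} for a fixed contact point, with $u_\Lambda=0$ and $f=0$. We construct a formal solution $\sum_{q\in\cQ}\zz_q$, where $\zz_q$ is $r^q$ times a polynomial in $\log r$. Let $\zz_{\lambda_1}$ be the leading term in \eqref{obtuse}. For $q>\lambda_1$, the part of $\cN$ with exponent $q$ depends only on the earlier terms, by Lemma~\ref{lem-red}. The equation $\cL(r\pa_r)\zz=a\,r^q\log^lr$ is solved by the residue of $l!\,r^\lambda(\lambda-q)^{-l-1}\cL(\lambda)^{-1}a$ at $\lambda=q$. This defines $\zz_q$, and all terms vanish for $t\le0$. Borel's lemma gives a function $\zz$ with this expansion which vanishes for $t\le0$. It solves \eqref{red} up to errors which are flat, that is, which lie in every $\cO^M$.

For small $T$ choose drops $\Omega(t)$, $t<T$, with fixed contact points and constant area, which are independent of $t\le0$ and smooth away from the contact points. We require that the free surface is given by $\vartheta$ near the first contact point and is a fixed segment with angle $\theta$ near the second. The velocity of the stream function $\psi:=\int_0^{\ph^*}r\uu_r\,d\ph^*$ differs from $\uu$ by a flat function. We cut off $\psi$ and $p=\pp/r$ away from the first contact point.

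The boundary conditions in \eqref{fbp} prescribe three things in turn. First, they prescribe $\psi$ on $\pa\Omega(t)$, as a primitive of the normal velocity; this is consistent because the area is constant. Second, they prescribe $\pa_n^2\psi$ in terms of the boundary values of $\psi$ and $\pa_n\psi$. Third, they prescribe $p$ on $\Gamma(t)$. The errors in these conditions are smooth and are flat at both contact points. We remove them in this order by adding to $\psi$ and $p$ smooth functions which are flat at the contact points, and which for $\psi$ vanish for $t\le0$. Now define $f$ by the momentum equation. It is smooth and is flat at the contact points, so all its derivatives are locally bounded on the Lipschitz space-time domain. It therefore extends to a smooth function on $\R\times\R^2$, after decreasing $T$ if necessary.
\end{proof}

\appendix

\section{Stokes Problem on the Wedge}\label{app}

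For $\zz=(\uu,\pp,\vartheta)$, where $\uu$ and $\pp$ are smooth functions of $\ph\in[0,\theta]$ and $\vartheta$ is a number, let $\cL(\lambda)\zz$ be the collection of the expressions
\begin{equation}\label{pencil}
\begin{aligned}
&-(\pa_\ph^2+\lambda^2-1)\uu_r+2\pa_\ph\uu_\ph+(\lambda-1)\pp,\qquad(\lambda+1)\uu_r+\pa_\ph\uu_\ph&&\text{in }(0,\theta),\\
&-(\pa_\ph^2+\lambda^2-1)\uu_\ph-2\pa_\ph\uu_r+\pa_\ph\pp,\qquad-(\pa_\ph^2+\lambda^2)\uu_y&&\text{in }(0,\theta),\\
&\uu_\ph,\qquad\pa_\ph\uu_r+(\lambda-1)\uu_\ph,\qquad\pa_\ph\uu_y&&\text{at }\ph\in\{0,\theta\},\\
&\lambda(\lambda+1)\vartheta+\pp-2(\pa_\ph\uu_\ph+\uu_r)&&\text{at }\ph=\theta .
\end{aligned}
\end{equation}
We write $\pi_k:=k\pi/\theta$.

\begin{lemma}[Problem in Mellin variables]\label{lem-pen}
On smooth data, $\cL(\lambda)$ has an inverse which is meromorphic in $\Re\lambda>0$. Its poles lie in $\{1\}\cup\{\pi_k,\pi_k\pm1:k\ge1\}\subset\cQ$. In vertical strips and away from the poles, each $C^j$-norm of the solution is bounded by a power of $1+|\lambda|$ times some $C^{j'}$-norm of the data. Moreover:
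\begin{enumerate}
\item If $\lambda_1<1$, the pole at $\lambda_1$ is simple, and the residue takes values in the span of $(\be,0,\frac2{\lambda_1+1})$.
\item If $\lambda_1>1$, the component $\uu$ is holomorphic at $\lambda=1$. If $\lambda_1=1$, it has at most a simple pole there, whose residue is a multiple of $\be$.
\end{enumerate}
\end{lemma}

\begin{proof}
The last line of \eqref{pencil} only determines $\vartheta$. The data in the third line are removed by subtracting polynomials in $\ph$ and $\lambda$. We then expand $\uu_r$, $\pp$, $\uu_y$ in the functions $\cos\pi_k\ph$ and $\uu_\ph$ in $\sin\pi_k\ph$. The equation for $\uu_y$ becomes multiplication by $\pi_k^2-\lambda^2$. On the coefficients of $(\uu_r,\uu_\ph,\pp)$ for $k\ge1$, and of $(\uu_r,\pp)$ for $k=0$, the operator acts by the matrices
\[
\begin{pmatrix}\pi_k^2+1-\lambda^2&2\pi_k&\lambda-1\\2\pi_k&\pi_k^2+1-\lambda^2&-\pi_k\\\lambda+1&\pi_k&0\end{pmatrix}
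\qquad\text{and}\qquad
\begin{pmatrix}1-\lambda^2&\lambda-1\\\lambda+1&0\end{pmatrix}.
\]
Their determinants are $((\pi_k-1)^2-\lambda^2)((\pi_k+1)^2-\lambda^2)$ and $1-\lambda^2$. This gives the set of poles, which lies in $\cQ$ because $\pi_k=k\lambda_1+k$.

In a vertical strip, the first determinant is bounded below by a multiple of $(|\Im\lambda|+\pi_k)^4$ once $|\Im\lambda|+\pi_k$ is large. The cofactors have degree at most four. Hence the inverse is meromorphic on $L^2(0,\theta)$, and bounded away from the poles. The differential equations successively express $\pa_\ph\uu_\ph$, $\pa_\ph^2\uu_r$, $\pa_\ph\pp$ and $\pa_\ph^2\uu_y$ by quantities already estimated. This gives smoothness, the boundary conditions and the polynomial bounds.

At $\lambda=\lambda_1$ the determinant for $k=1$ has a simple zero, and the kernel is spanned by $(1,-1,0)$. This corresponds to $\uu=\be$ and $\pp=0$, and the last line of \eqref{pencil} gives $\vartheta=2/(\lambda_1+1)$. The only other block which can be singular for $0<\Re\lambda\le\min\{1,\lambda_1\}$ is the one for $k=0$, at $\lambda=1$. There $\uu_r$ is determined by the divergence equation and has no pole. This proves (i) and (ii).
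\end{proof}

\begin{lemma}[Expansion for the linear problem]\label{lem-mel}
Let $0<\delta<\min\cQ$ and $\zz\in\cO^\delta$. If $\cL(r\pa_r)\zz\in\cP^M$ with $M>\delta$, then $\zz\in\cP^{M'}$ for all $M'<M$.
\end{lemma}

\begin{proof}
We may assume that $M'>\delta$ and $M'\notin\cQ$. We multiply $\zz$ by a cut-off function $\zeta(r)$ which equals one near $r=0$. This changes $g:=\cL(r\pa_r)\zz$ only away from $r=0$. Let $\hat g(\lambda):=\int_0^\infty r^{-\lambda}g\,\frac{dr}r$. For an element of $\cO^q$ with bounded support, this transform is holomorphic in $\Re\lambda<q$. The transform of $\zeta r^q\log^lr$ is meromorphic in $\mathbb C$, with a single pole of order $l+1$ at $q$. Both decrease rapidly as $|\Im\lambda|\to\infty$, together with all derivatives in $(t,y,\ph)$. Thus $\hat g$ is meromorphic in $\Re\lambda<M$ with poles in $\cQ$, and
\[
\zeta\zz=\frac1{2\pi i}\int_{\Re\lambda=\delta/2}r^\lambda\,\cL(\lambda)^{-1}\hat g(\lambda)\,d\lambda .
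\]
By Lemma~\ref{lem-pen} we may shift the contour to $\Re\lambda=M'$. The residues are finite sums of terms $a(t,y,\ph)r^q\log^lr$ with $q\in\cQ$. Their coefficients are smooth, because $\cL$ does not depend on $(t,y)$. The shifted integral belongs to $\cO^{M'}$.
\end{proof}

\end{document}
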